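# Adapted Shifts of Brownian Motion with a Prescribed Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which laws can be given to a Brownian motion by adding a square-integrable drift adapted to its own filtration. They are exactly the laws that are absolutely continuous with respect to Wiener measure, whether or not the associated stochastic differential equation has a strong solution. The drift can be taken arbitrarily close in $L^2$ to the Föllmer drift, so the infimum of its energy is the relative entropy. The proof, like the theory of distributional compatibility of Shen, Shen, Wang and Wang, needs spare randomness, which it draws from Tsirelson's counterexample. We then treat adapted maps onto arbitrary laws of continuous processes, and give an application to stochastic control under constraints on the law.

**Keywords**: Wiener space, change of measure, causal transport, strong solution, relative entropy.

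## 1 Introduction

### 1.1 The main problem

The simplest way to change the law of a Brownian motion is to add a drift. Let $W$ be a $d$-dimensional Brownian motion on $[0,1]$ with law $P$. If $u$ is non-anticipating and $\int_0^1|u_t|^2dt<\infty$ almost surely, then $W+\int_0^\cdot u_t\,dt$ has a law $Q\ll P$. Conversely, every $Q\ll P$ is the law of a weak solution of
$$dX_t=b_t(X)\,dt+dW_t,\tag{1.1}$$
where $b$ is the *Föllmer drift* of $Q$. Tsirelson [17] showed that such a solution may contain randomness that is not in $W$, even for bounded $b$. This leads to the following question.

(A) Given $Q\ll P$, is there a drift $u$, adapted to the filtration of $W$, such that $W+\int_0^\cdot u_t\,dt$ has law exactly $Q$?

The energy of such a drift is at least the relative entropy $H(Q|P)$, so there is also a quantitative question.

(B) Can $\frac12\mathbb E\int_0^1|u_t|^2dt$ be brought arbitrarily close to $H(Q|P)$ while the law remains exactly $Q$?

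Question (A) is the adapted case of the representation problem studied by Feyel, Üstünel and Zakai [9] and by Üstünel [18]. Question (B) asks whether the causal Monge and Kantorovich problems of Lassalle [13] have the same value for the Cameron–Martin cost. To the best of our knowledge, both have remained open.

A few cases show where the difficulty lies. If (1.1) has a strong solution, then $u=b(X)$ answers both questions. This covers Gaussian laws equivalent to $P$ (Hitsuda [11]). If $u$ may anticipate and $H(Q|P)<\infty$, optimal transport provides a shift (Feyel and Üstünel [8]). In Tsirelson's example neither route gives an adapted drift. One needs a drift different from $b(X)$ which leaves no trace of this difference in the law of $X$.

Our main result answers both questions in full.

**Theorem 1.1.** *Let $Q$ be a probability measure on path space. There is a drift $u$ adapted to $W$, with $\int_0^1|u_t|^2dt<\infty$ almost surely, such that $U=W+\int_0^\cdot u_t\,dt$ has law $Q$, if and only if $Q\ll P$. In that case:*

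*(i) for every $\varepsilon>0$, $u$ can be chosen with $\mathbb E\int_0^1|u_t-b_t(U)|^2dt\le\varepsilon$;*

*(ii) the infimum of $\frac12\mathbb E\int_0^1|u_t|^2dt$ over all such drifts is $H(Q|P)$;*

*(iii) if $Q$ is equivalent to $P$, the drift in (i) can also be chosen with $\mathbb E\exp\big(-\int_0^1u_t\,dW_t-\frac12\int_0^1|u_t|^2dt\big)=1$.*

We prove more: adapted drifts are generic among all non-anticipating drifts that produce $Q$ (Theorem 3.6). Section 4 gives the analogous result for adapted maps onto arbitrary laws, and Section 5 applies Theorem 3.6 to a control problem.

### 1.2 Relation to earlier work

**Distributional compatibility.** Shen, Shen, Wang and Wang [16] ask when one random variable can have prescribed laws under several measures. They reduce this to a conditional expectation identity between densities. They solve the identity exactly when there is a spare continuous random variable independent of the densities, and approximately on any atomless space. The same identity and a spare variable also appear in our proof. Their maps need not be adapted, and Wiener space has no variable independent of $W$. We show that a small adapted shift almost creates one, and that the remaining error can be removed.

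**Adapted shifts on Wiener space.** Üstünel [18] gives criteria for a density to be represented by an adapted shift satisfying the condition in (iii). He also shows that such a shift is invertible exactly when its energy equals the entropy. The existence results known to us either rest on strong solvability of (1.1) or reach $Q$ only approximately, as in [9] and in proofs of the Boué–Dupuis formula [3, 14].

**Causal transport.** Lassalle [13] showed that the weak solution of (1.1) is an optimal causal coupling, and that it is given by a map exactly when the solution is strong. Beiglböck and Lacker [1] prove that adapted maps are dense among causal couplings when the target law may vary. Beiglböck, Pammer and Schrott [2] keep both marginals fixed in discrete time. Cont and Lim [5] study bicausal maps between laws of stochastic differential equations. Here time is continuous and the target law is fixed exactly.

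**Ergodic theory.** Passing from approximate to exact maps by Baire's theorem is the device of Burton and Rothstein [4] for the theorems of Sinai and Ornstein. The argument in Section 4 is in the spirit of Vershik's lacunary isomorphism theorem [19].

### 1.3 Notation

Let $\Omega$ be the space of continuous paths $[0,1]\to\mathbb R^d$ starting at $0$, with the supremum norm and Wiener measure $P$. Let $\mathbb H=L^2([0,1];\mathbb R^d)$, with norm $\|\cdot\|$, and put $Jh=\int_0^\cdot h_t\,dt$. The path $w$ stopped at time $t$ is $w^t$.

Laws carry the weak topology, and $d_{TV}(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. We write $Y\cdot P$ for the measure with density $Y$, and $\mathcal E(M)$ for the stochastic exponential of $M$ at time $1$. Stopping times take values in $[0,1]\cup\{\infty\}$, and a process evaluated at $\infty$ means its value at $1$. "Uniform" means uniformly distributed on $[0,1]$.

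## 2 Representability and an equivalent condition

**Definition 2.1.** A *weak shift* is a pair $(W,u)$ on a filtered probability space, where $W$ is a Brownian motion of the filtration, $u$ is progressive, and $\|u\|<\infty$ almost surely. Its *output* is $X=W+Ju$. The shift is *strong* if $u$ is adapted to the augmented filtration of $W$. We then realize it on $(\Omega,P)$, and write $U$ for its output and $\pi_u$ for the law of $(W,u)$. A law is *representable* if it is the output law of a strong shift.

We use three classical facts; see [15, Chapter 7], [10] and [14].

(F1) The output law of a weak shift is absolutely continuous with respect to $P$.

(F2) Let $Q\ll P$ have continuous density process $L$. There is a predictable $b$, vanishing after $L$ hits zero, with $dL_t=L_tb_t\,dw_t$. Almost surely under $P$, we have $L_t>0$ if and only if $\int_0^t|b_s|^2ds<\infty$, and then $\log L_t=\int_0^tb_s\,dw_s-\frac12\int_0^t|b_s|^2ds$. Under $Q$, the pair $(w-Jb,b)$ is a weak shift with output $w$. We denote its law by $\pi^Q$.

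(F3) $H(Q|P)=\frac12\mathbb E^Q\|b\|^2\le\frac12\mathbb E\|u\|^2$ for every weak shift with output law $Q$.

The next lemma is the identity of [16, Theorem 2.2 and Proposition 4.2] for two measures.

**Lemma 2.2.** *Let $X$ be a Brownian motion under $P_0$, and let $\mathbb P=Y\cdot P_0$ be a probability measure. Then $X$ has law $Q$ under $\mathbb P$ if and only if*
$$\mathbb E^{P_0}[Y\mid X]=L_1(X).\tag{2.1}$$

*Proof.* For every Borel set $A$, we have $\mathbb P(X\in A)=\mathbb E^{P_0}[Y\mathbf 1_A(X)]$ and $Q(A)=\mathbb E^{P_0}[L_1(X)\mathbf 1_A(X)]$. ∎

Suppose a strong shift satisfies the condition in Theorem 1.1(iii), and put $P_0=\mathcal E(-\int u\,dW)\cdot P$. Then $U$ is a Brownian motion under $P_0$. So $U$ represents $Q$ exactly when it makes $(P_0,P)$ compatible with $(P,Q)$ in the sense of [16]. The choice $u=b(U)$ solves (2.1) with no averaging on the left. We shall use solutions in which the averaging is not trivial.

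## 3 Characterizing representability via weak shifts

### 3.1 Preliminaries on causal laws

Let $S$ be $\mathbb H$ or $C([0,1];\mathbb R^k)$. For $y\in\mathbb H$, put $y^t=y\mathbf 1_{[0,t]}$. A law $\pi$ of $(w,y)\in\Omega\times S$ is *causal* if $w$ has law $P$ and, for each $t$, the increments of $w$ after $t$ are independent of $(w^t,y^t)$. Since the law of the increments is fixed, the causal laws form a closed convex set. For $S=\mathbb H$ they are exactly the laws of weak shifts.

The distance of a causal law from being given by a map is measured by
$$D(\pi)=\inf_g\int\big(\|y-g(w)\|_S\wedge1\big)\,d\pi,$$
where $g$ ranges over Borel maps $\Omega\to S$.

**Lemma 3.1.** *On causal laws, $D$ is upper semicontinuous, and $|D(\pi)-D(\pi')|\le d_{TV}(\pi,\pi')$. Moreover, $D(\pi)=0$ if and only if $y$ is adapted to the augmented filtration of $w$.*

*Proof.* Borel maps can be approximated in $P$-probability by continuous ones. So $D$ is an infimum of continuous functions of $\pi$. The total variation bound is immediate, and so is $D(\pi)=0$ for adapted $y$.

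If $D(\pi)=0$, choose $g_n$ with summable errors. Then $g_n(w)\to y$ almost surely, so $y$ is a function of $w$. For bounded Borel $\varphi$, causality now gives $\varphi(y^t)=\mathbb E[\varphi(y^t)\mid w]=\mathbb E[\varphi(y^t)\mid w^t]$. ∎

The next lemma is an adapted form of the use of a spare variable in [16, Lemma 3.18].

**Lemma 3.2.** *Let $W$ be an $(\mathcal F_t)$-Brownian motion and $t_1<\dots<t_n$. Let $Y$ be $\mathcal F_0$-measurable and $a_k$ be $\mathcal F_{t_k}$-measurable, with values in Polish spaces. There are Borel maps $f_k$ such that, for $r$ uniform and independent of $(Y,W)$,*
$$\big(Y,W,(a_k)_k\big)\overset{d}{=}\big(Y,W,(f_k(Y,W^{t_k},r))_k\big).$$

*Proof.* The conditional law of $a_k$ given $(Y,W,a_1,\dots,a_{k-1})$ depends on $W$ only through $W^{t_k}$. Every kernel into a Polish space is realized by a Borel function of its argument and an independent uniform variable [12, Lemma 3.22]. Split $r$ into $n$ independent uniform variables and argue by induction on $k$. ∎

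**Lemma 3.3.** *Let $f$ be a Borel map between Polish metric spaces. Suppose the laws of $\xi_n$ and of $\xi_n'$ converge to $\mu$ in total variation, and $\operatorname{dist}(\xi_n,\xi'_n)\to0$ in probability. Then $\operatorname{dist}(f(\xi_n),f(\xi_n'))\to0$ in probability.*

*Proof.* By Lusin's theorem, $f$ is uniformly continuous on compact sets of $\mu$-measure arbitrarily close to $1$. ∎

Now fix $Q\ll P$ with Föllmer drift $b$. Let $\mathcal K(Q)$ be the set of laws of weak shifts with output law $Q$. It is closed and convex, and it contains $\pi^Q$. Define
$$c(\pi)=\mathbb E^\pi\|u-b(X)\|^2,\qquad \gamma(\pi)=\mathbb E^\pi\,\mathcal E\Big(-\int u\,dW\Big)\le1 .$$
The functional $c$ is affine, and $c(\pi^Q)=0$. The functional $\gamma$ is affine and lower semicontinuous on the laws of weak shifts; see Appendix A.2.

Skorokhod's representation theorem and Lemma 3.3 give the following. Suppose the laws of weak shifts $(W_n,u_n)$ converge to $\pi\in\mathcal K(Q)$, and their output laws converge to $Q$ in total variation. Then
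$$\|u_n-b(X_n)\|^2\to\|u-b(X)\|^2\quad\text{in law on }[0,\infty].\tag{3.1}$$
In particular, $c$ is lower semicontinuous on $\mathcal K(Q)$. Hence, for $s\in(0,\infty]$,
$$\mathcal K_s(Q)=\{\pi\in\mathcal K(Q):c(\pi)\le s\}$$
is a nonempty Polish space.

### 3.2 Almost representability

Tsirelson's example, read backwards, shows that a small shift almost frees a uniform variable.

**Lemma 3.4.** *For $\delta\in(0,1]$, there are an adapted drift $\tau$ on $(\Omega,P)$ with $|\tau_t|\le\mathbf 1_{[0,\delta]}(t)$, and a function $\xi$ of $w^\delta$, with the following property. If $G=w-J\tau$, then the law of $(G,\xi)$ is within $\sqrt\delta/2$ in total variation of $P\otimes\mathrm{Unif}[0,1]$.*

The proof is Tsirelson's computation, and is recalled in Appendix A.1. The lemma yields an adapted analogue of the almost compatibility of [16, Definition 3.9].

**Proposition 3.5.** *For every $\pi\in\mathcal K(Q)$ there are strong shifts with bounded drifts $u_m$ such that $\pi_{u_m}\to\pi$ weakly and $\mathrm{Law}(U_m)\to Q$ in total variation.*

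*Proof.* Let $(W,u)$ have law $\pi$ under $\mathbb P$. For $h\in\mathbb H$, let $A_mh$ vanish on $[0,\frac1m]$. On $(\frac km,\frac{k+1}m]$, for $1\le k<m$, let it equal the average of $h$ over $(\frac{k-1}m,\frac km]$. The operators $A_m$ are contractions and converge strongly to the identity.

Let $a$ be $A_mu$ with each value of norm greater than $m$ replaced by $0$. The values of $A_mu$ have norm at most $\sqrt m\|u\|$, so $\|u-a\|\to0$ almost surely as $m\to\infty$. Choose $\alpha_m\to0$ with $\mathbb P(\|u-a\|^2\ge\alpha_m)\le\alpha_m$.

Let $\rho$ be the first time at which $\int_0^t|u-a|^2$ reaches $\alpha_m$, and set
$$h=(u-a)\mathbf 1_{[0,\rho]},\qquad \tilde{\mathbb P}=\mathcal E\Big(-\int h\,dW\Big)\cdot\mathbb P,\qquad\tilde W=W+Jh .$$
Then $(\tilde W,a)$ is a weak shift under $\tilde{\mathbb P}$. Pinsker's inequality gives $d_{TV}(\tilde{\mathbb P},\mathbb P)\le\sqrt{\alpha_m}/2$. Also $\|\tilde W-W\|_\infty\le\sqrt{\alpha_m}$, and $\tilde W+Ja=W+Ju$ on $\{\rho=\infty\}$. Hence, under $\tilde{\mathbb P}$, the law of $(\tilde W,a)$ converges weakly to $\pi$, and its output law converges to $Q$ in total variation.

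Apply Lemma 3.2 under $\tilde{\mathbb P}$ to the values of $a$. Then $(\tilde W,a)$ has the law of $(w,f(w,r))$ under $P\otimes\mathrm{Unif}[0,1]$. Here $f(w,r)$ is bounded by $m$, vanishes on $[0,\frac1m]$, and depends only on $(w^{k/m},r)$ on $(\frac km,\frac{k+1}m]$.

Take $\tau,G,\xi$ from Lemma 3.4 with $\delta=1/m$, and define
$$u_m=-\tau+f(G,\xi).$$
This drift is bounded. It is adapted, because $\xi$ is known at time $1/m$ and is not used earlier. Its output is $U_m=G+Jf(G,\xi)$.

The law of $(G,f(G,\xi))$ is within $1/(2\sqrt m)$ in total variation of the law of $(\tilde W,a)$ under $\tilde{\mathbb P}$. This gives the convergence of $\mathrm{Law}(U_m)$. Since $\|w-G\|_\infty\le1/m$ and $\|u_m-f(G,\xi)\|\le1/\sqrt m$, it also gives $\pi_{u_m}\to\pi$. ∎

### 3.3 Equivalence of absolute continuity and representability

**Theorem 3.6.** *Let $Q\ll P$ and $s\in(0,\infty]$. The laws of strong shifts form a dense $G_\delta$ subset of $\mathcal K_s(Q)$. If $Q$ is equivalent to $P$, the same holds for the laws of strong shifts with $\gamma=1$.*

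The proof rests on a lemma that corrects the law of an almost representing shift. The correction uses extra randomness, but only on an event of small probability.

**Lemma 3.7.** *Let $u$ be the bounded drift of a strong shift, and put $\Gamma=\|u-b(U)\|^2\in[0,\infty]$. Let $K>0$ and $\theta\in(0,1)$ satisfy*
$$d_{TV}(\mathrm{Law}(U),Q)+P(\Gamma\ge K)\le\theta^2 .$$
*Then there is $\pi\in\mathcal K(Q)$ with*
$$d_{TV}(\pi,\pi_u)\le3\theta,\qquad c(\pi)\le\mathbb E[\Gamma\wedge K]+2\theta\log(1/\theta).$$
*If $Q$ is equivalent to $P$, then also $\gamma(\pi)\ge1-\theta$.*

*Proof.* Let $(\mathcal F_t)$ be the augmented filtration of $W$, and put $P_0=\mathcal E(-\int u\,dW)\cdot P$. Under $P_0$, the output $U$ is an $(\mathcal F_t)$-Brownian motion. The density process $Z$ of $P$ with respect to $P_0$ satisfies $dZ=Zu\,dU$. We abbreviate $L_t(U)$ and $b_t(U)$ to $L_t$ and $b_t$. Then $L$ is an $(\mathcal F_t)$-martingale under $P_0$.

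*Step 1: switching to the dynamics of $Q$.* Let $\zeta$ be the first time at which $\int_0^t|u-b|^2$ reaches $K$. Thus $\{\zeta\le1\}=\{\Gamma\ge K\}$, and $L_\zeta>0$ by (F2). For a stopping time $\rho\le\zeta$, define
$$Y^\rho_t=Z_{t\wedge\rho}\frac{L_t}{L_{t\wedge\rho}},\qquad u^\rho=u\mathbf 1_{[0,\rho]}+b\mathbf 1_{(\rho,1]},\qquad W^\rho=U-Ju^\rho .$$
We have $dY^\rho=Y^\rho u^\rho\,dU$ and $\mathbb E^{P_0}[Y_1^\rho\mid\mathcal F_\rho]=Z_\rho$. So $Y^\rho$ is a $P_0$-martingale, and $\mathbb P^\rho=Y^\rho_1\cdot P_0$ is a probability measure that agrees with $P$ on $\mathcal F_\rho$.

Under $\mathbb P^\rho$ we have $L_1>0$, and hence $\|u^\rho\|<\infty$. By Girsanov's theorem, $(W^\rho,u^\rho)$ is a weak shift under $\mathbb P^\rho$ with output $U$. On $\{\rho=\infty\}$, this pair equals $(W,u)$ and the measures $\mathbb P^\rho$ and $P$ coincide.

*Step 2: domination by $Q$.* Let $Q'$ be the law of $U$ under $\mathbb P^\zeta$, and let $L'$ be its continuous density process with respect to $P$. The hypothesis gives $d_{TV}(Q',Q)\le\theta^2$. On path space define
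$$\sigma=\inf\{t:L_t\le(1-\theta)L'_t\}.$$
By continuity, $L_\sigma=(1-\theta)L'_\sigma$ on $\{\sigma\le1\}$. Hence $Q(\sigma\le1)=(1-\theta)Q'(\sigma\le1)$. So $\theta\,Q'(\sigma\le1)\le\theta^2$, that is,
$$Q'(\sigma\le1)\le\theta.\tag{3.2}$$

Write $\sigma$ also for $\sigma(U)$, and take $\rho=\zeta\wedge\sigma$. With the convention $0/0=0$, we have $Y_1^\rho=Y_\sigma^\zeta L_1/L_\sigma$. Under $P_0$, the increments of $U$ after $\sigma$ are independent of $\mathcal F_\sigma$. Therefore
$$\mathbb E^{P_0}[Y^\zeta_\sigma\mid U]=\mathbb E^{P_0}[Y^\zeta_\sigma\mid\mathcal F^U_\sigma]=L'_\sigma,$$
where $(\mathcal F^U_t)$ is the augmented filtration of $U$.

By Lemma 2.2, the law $Q''$ of $U$ under $\mathbb P^\rho$ has density $L'_\sigma L_1/L_\sigma$. On $\{\sigma\le1\}$ this equals $L_1/(1-\theta)$. On $\{\sigma=\infty\}$ it equals $L_1'<L_1/(1-\theta)$. Thus $(1-\theta)Q''\le Q$.

*Step 3: supplying the missing mass.* The measure $R=\theta^{-1}(Q-(1-\theta)Q'')$ is a probability measure, and $R\le Q/\theta$. Set
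$$\pi=(1-\theta)\,\mathrm{Law}_{\mathbb P^\rho}(W^\rho,u^\rho)+\theta\,\pi^R .$$
Its output law is $(1-\theta)Q''+\theta R=Q$, so $\pi\in\mathcal K(Q)$.

Since $P$ and $\mathbb P^\zeta$ coincide on $\{\zeta=\infty\}$, (3.2) gives $P(\rho\le1)\le\theta^2+\theta$. The last sentence of Step 1 then yields $d_{TV}(\pi,\pi_u)\le\theta+P(\rho\le1)\le3\theta$.

For the first component of $\pi$,
$$\mathbb E^{\mathbb P^\rho}\|u^\rho-b\|^2=\mathbb E^P\int_0^{\rho\wedge1}|u_t-b_t|^2dt\le\mathbb E[\Gamma\wedge K].$$
For the second, let $L^R$ and $b^R$ be the density process and Föllmer drift of $R$, and put $B=w-Jb^R$. Under $R$, the process $B$ is a Brownian motion, and (F2) gives
$$\int_0^t(b^R-b)\,dB+\frac12\int_0^t|b^R-b|^2\,ds=\log\frac{L^R_t}{L_t}\le\log\frac1\theta .$$
Localizing and taking expectations gives $\mathbb E^R\|b^R-b\|^2\le2\log(1/\theta)$. This proves the bound on $c(\pi)$.

Finally, let $Q$ be equivalent to $P$. Then $Y_1^\rho>0$ almost surely under $P_0$, and $\mathcal E(-\int u^\rho\,dW^\rho)=1/Y_1^\rho$. This variable has mean $1$ under $\mathbb P^\rho$, so $\gamma(\pi)\ge1-\theta$. ∎

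*Proof of Theorem 3.6.* Let $O_n=\{\pi\in\mathcal K_s(Q):D(\pi)<1/n\}$. By Lemma 3.1, these sets are open, and their intersection is the set of laws of strong shifts in $\mathcal K_s(Q)$. For the second assertion, add the open condition $\gamma(\pi)>1-1/n$ to the definition of $O_n$. By Baire's theorem, it suffices to show that each $O_n$ is dense.

Let $\pi\in\mathcal K_s(Q)$. If $s<\infty$, we may assume $c(\pi)<s$, after mixing $\pi$ with a small multiple of $\pi^Q$. Take $u_m$ from Proposition 3.5, and put $\Gamma_m=\|u_m-b(U_m)\|^2$.

Fix $\theta\in(0,1)$, and choose $K$ with $\pi(\|u-b(X)\|^2\ge K)<\theta^2$. By (3.1), the hypothesis of Lemma 3.7 holds for $u_m$ when $m$ is large, and $\lim_m\mathbb E[\Gamma_m\wedge K]\le c(\pi)$. For large $m$ the lemma gives $\pi'\in\mathcal K(Q)$ with
$$d_{TV}(\pi',\pi_{u_m})\le3\theta,\qquad c(\pi')\le c(\pi)+\theta+2\theta\log(1/\theta).$$
Since $D(\pi_{u_m})=0$, we get $D(\pi')\le3\theta$. In the equivalent case, also $\gamma(\pi')\ge1-\theta$. Taking $\theta$ small and then $m$ large puts $\pi'$ in $O_n$ and in any given neighbourhood of $\pi$. ∎

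*Proof of Theorem 1.1.* Necessity is (F1). Sufficiency, (i) and (iii) follow from Theorem 3.6 with $s=\varepsilon$. For (ii), the lower bound is (F3). The drift in (i) satisfies $(\mathbb E\|u\|^2)^{1/2}\le(2H(Q|P))^{1/2}+\sqrt\varepsilon$, which gives the upper bound. ∎

Three special cases illustrate the theorem.

1. *Tsirelson's law.* If $c(\pi)=0$, then $u=b(X)$ and $\pi=\pi^Q$. So $\varepsilon=0$ is possible in Theorem 1.1(i) exactly when $\pi^Q$ is strong. For Tsirelson's law, every $\varepsilon>0$ is possible and $\varepsilon=0$ is not.

2. *Wiener measure itself.* Let $R_\pm=(1\pm\frac12\operatorname{sgn}w_1^{(1)})\cdot P$, where $w^{(1)}$ is the first coordinate. For small $\lambda>0$, the law $(1-\lambda)\pi^P+\frac\lambda2(\pi^{R_+}+\pi^{R_-})$ lies in $\mathcal K_\varepsilon(P)$ and gives positive mass to $\{u\ne0\}$. The latter condition is open. Hence there are nonzero adapted drifts of arbitrarily small energy for which $W+Ju$ is a Brownian motion in its own filtration.

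3. *Non-Brownian filtrations.* Dubins, Feldman, Smorodinsky and Tsirelson [7] constructed a law equivalent to $P$ whose filtration is not generated by any Brownian motion. This law is nevertheless representable.

**Remark 3.8.** The proof gives no formula for $u$. We also do not claim that $u$ can be chosen bounded when $b$ is bounded.

## 4 Adapted maps onto general laws

We now drop the requirement that the map be a shift. Let $\nu$ be any law on $C([0,1];\mathbb R^k)$, and let $\mathcal C(\nu)$ be the set of causal laws with second marginal $\nu$. This set is closed and contains $P\otimes\nu$.

**Theorem 4.1.** *The following are equivalent:*

*(i) some process adapted to the augmented filtration of $W$ has law $\nu$;*

*(ii) the germ field $\bigcap_{t>0}\sigma(y^t)$ is trivial under $\nu$;*

*(iii) the laws of pairs $(W,X)$ with $X$ adapted to $W$ form a dense $G_\delta$ subset of $\mathcal C(\nu)$.*

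*Proof.* Clearly (iii) implies (i), and (i) implies (ii) by Blumenthal's zero–one law. Assume (ii). By Lemma 3.1 and Baire's theorem, it suffices to approximate each $\pi\in\mathcal C(\nu)$ by elements of $\mathcal C(\nu)$ with arbitrarily small $D$.

Let $(\bar W,\bar X)$ have law $\pi$, and fix $m\ge3$. Let $\bar Y$ be the restriction of $(\bar W,\bar X)$ to $[0,2/m]$, and let $\bar V_t=\bar W_{2/m+t}-\bar W_{2/m}$. Apply Lemma 3.2 to $\bar Y$, $\bar V$ and the increment paths of $\bar X$ on the intervals $[\frac{j-1}m,\frac jm]$, $3\le j\le m$. This gives a Borel map $\Phi$ such that $(\bar W,\Phi(\bar Y,\bar V,r))$ has law $\pi$, for $r$ uniform and independent. On $[0,2/m]$, the path $\Phi$ is the second component of $\bar Y$. On $[0,j/m]$, it depends only on $(\bar Y,\bar V^{(j-2)/m},r)$.

For $\delta\le1/m$, let $\kappa_\delta(x,\cdot)$ be the conditional law of $\bar Y$ given $\bar X^\delta=x$. By (ii) and reverse martingale convergence, $\kappa_\delta(\bar X^\delta,\cdot)$ converges weakly to $\mathrm{Law}(\bar Y)$, almost surely, along a sequence $\delta\downarrow0$. So the expected Wasserstein distance between these laws tends to $0$, for the supremum metric truncated at $1$.

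Now take a Brownian motion $W$, a path $x$ with the law of $\bar X^\delta$, and a uniform variable $r'$, all independent. From $W^\delta$, generate a copy $Y$ of $\bar Y$ and an independent uniform variable $r$. Put $V_t=W_{\delta+t}-W_\delta$ for $t\le1-2/m$. From $(x,Y,r')$, generate $Y'$ so that, given $x$, the pair $(Y,Y')$ is an optimal coupling of $\mathrm{Law}(\bar Y)$ and $\kappa_\delta(x,\cdot)$. Such couplings can be chosen measurably in $x$ [20, Corollary 5.22].

Then $Y'$ has the law of $\bar Y$, and $(Y,Y')$ is independent of $(V,r)$. Set
$$X=\Phi(Y,V,r),\qquad X'=\Phi(Y',V,r).$$
Both paths have law $\nu$, and $X$ is a function of $W$. By Lemma 3.3, $\|X-X'\|_\infty\to0$ in probability as $\delta\downarrow0$ along the sequence.

We check that $X'$ is adapted to $\sigma(x,r',W^t)$. On $[0,\delta]$ it equals $x$. On $[\delta,2/m]$ it is read from $Y'$, which is known at time $\delta$. On $[\frac{j-1}m,\frac jm]$, for $j\ge3$, it uses $W$ only up to time $\delta+\frac{j-2}m\le\frac{j-1}m$. Hence $\mathrm{Law}(W,X')\in\mathcal C(\nu)$, and its value of $D$ tends to $0$ with $\delta$.

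Finally, let $W'$ be the first component of $Y$, continued with the increments $V$. Then $(W',X)$ has law $\pi$. Moreover, $\|W'-W\|_\infty$ is at most the modulus of continuity of $W'$ at scale $2/m$ plus twice that of $W$. Taking $m$ large and then $\delta$ small brings $\mathrm{Law}(W,X')$ arbitrarily close to $\pi$. ∎

## 5 Application to a control problem with constraints on the law

Consider the problem of minimizing
$$\mathbb E[C(X,u)]+\Psi(\mathrm{Law}(X)),\qquad X=W+Ju,\quad\mathbb E\|u\|^2<\infty.\tag{5.1}$$
The cost $C:\Omega\times\mathbb H\to\mathbb R$ is Borel in its first argument and continuous in its second, with
$$|C(x,h)|\le\mathrm{const}\cdot(1+\|x\|_\infty^2+\|h\|^2).$$
The function $\Psi$ is arbitrary, with values in $(-\infty,\infty]$. It can prescribe the terminal law, all one-dimensional marginals, or the whole law of $X$.

Equivalence of weak and strong formulations is usually proved under continuity in the law; see, for example, [6]. Here none is needed.

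**Corollary 5.1.** *The infimum in (5.1) is the same over strong shifts as over weak shifts.*

*Proof.* Let $(W,u)$ be a weak shift with $\mathbb E\|u\|^2<\infty$, law $\pi$ and output law $Q$. By (F3), $\mathbb E^Q\|b\|^2<\infty$, so $c(\pi)<\infty$. Theorem 3.6 gives strong shifts with output law $Q$ whose laws $\pi_n$ satisfy $\pi_n\to\pi$ and $c(\pi_n)\le c(\pi)+1/n$. The term $\Psi$ is the same for all of them.

Realize the convergence almost surely, as $(X_n,u_n)\to(X,u)$. By (3.1) and the bound on $c(\pi_n)$, the variables $\|u_n-b(X_n)\|^2$ are uniformly integrable. Since each $X_n$ has law $Q$, so are $\|u_n\|^2$ and $C(X_n,u_n)$.

For compact $N\subset\mathbb H$, the map $x\mapsto C(x,\cdot)|_N$ is Borel into the space of continuous functions on $N$. Lemma 3.3 gives $\sup_{h\in N}|C(X_n,h)-C(X,h)|\to0$ in probability. Tightness of $(u_n)$ and continuity in $h$ then give $C(X_n,u_n)\to C(X,u)$ in probability. The expectations therefore converge. ∎

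## A Appendix

### A.1 Proof of Lemma 3.4

Let $t_k=\delta2^{-k}$ and $\Delta_k=t_k-t_{k+1}$ for $k\ge0$. Let $\xi_k$ be the fractional part of $(w^{(1)}_{t_k}-w^{(1)}_{t_{k+1}})/\Delta_k$. Put $\tau_t=(\xi_{k+1},0,\dots,0)$ on $(t_{k+1},t_k]$, and $\tau_t=0$ elsewhere. Let $\xi=\xi_0$.

Under $P^\tau=\mathcal E(\int\tau\,dw)\cdot P$, the process $G$ is a Brownian motion in the filtration of $w$. Also $H(P|P^\tau)\le\delta/2$, so $d_{TV}(P,P^\tau)\le\sqrt\delta/2$. It remains to show that, under $P^\tau$, $\xi$ is uniform and independent of $G$.

Let $\chi(x)=e^{2\pi inx}$ for an integer $n\ne0$, and let $N_k=(G^{(1)}_{t_k}-G^{(1)}_{t_{k+1}})/\Delta_k$. Then $\chi(\xi_k)=\chi(\xi_{k+1})\chi(N_k)$. The variable $N_k$ is centred Gaussian with variance at least $1$, and it is independent of $w^{t_{k+1}}$. So $|\mathbb E\chi(\xi_k)|\le e^{-2\pi^2}|\mathbb E\chi(\xi_{k+1})|$. Iterating gives $\mathbb E\chi(\xi_k)=0$ for every $k$.

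If $g$ is a bounded function of the increments of $G$ after $t_k$, then
$$\mathbb E[\chi(\xi_0)g]=\mathbb E[\chi(\xi_k)]\;\mathbb E[\chi(N_0+\dots+N_{k-1})g]=0 .$$
As $k$ varies, these functions are dense in $L^2(\sigma(G))$. Hence $\mathbb E[\chi(\xi)\mid G]=0$ for every $n\ne0$, which proves the claim. ∎

### A.2 Properties of $\gamma$

With $A_m$ as in the proof of Proposition 3.5, the Riemann sum $I_m(w,h)=\int A_mh\,dw$ is continuous on $\Omega\times\mathbb H$. Let $(W,u)$ be a weak shift and $\alpha,\varepsilon>0$. Stopping when $\int_0^t|u-A_mu|^2$ reaches $\alpha$ gives
$$\mathbb P\Big(\Big|\int_0^1u\,dW-I_m(W,u)\Big|>\varepsilon\Big)\le\frac{\alpha}{\varepsilon^2}+\mathbb P(\|u-A_mu\|^2\ge\alpha).$$
So the stochastic integral is the limit in probability of $I_m(W,u)$. In particular, $\gamma$ depends only on the law of the shift, and is affine in it.

The operators $A_m$ converge uniformly on compact subsets of $\mathbb H$, so the approximation is uniform over any tight family of laws. Hence $\pi_n\to\pi$ implies that $(\int u\,dW,\|u\|)$ converges in law. Fatou's lemma gives $\gamma(\pi)\le\liminf_n\gamma(\pi_n)$. ∎
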